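\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathrm{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Irreducible characteristic polynomials and graphs determined by two eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a graph of order $n$ with characteristic polynomial $\chi(G;x)$. It is conjectured that $\chi(G;x)$ is irreducible over $\Q$ for almost all $G$. For random symmetric sign matrices, irreducibility has been proved under the extended Riemann hypothesis, and factors of degree up to about $n^{1/27}$ have been excluded without it. We prove unconditionally that, for an absolute constant $c>0$, almost all graphs have no eigenvalue of algebraic degree at most $cn$, and that a positive proportion of graphs have irreducible characteristic polynomial. Together with Xiang's theorem on the generalized spectrum, our results show that almost every graph is determined, among the graphs of its order, by a bounded number of eigenvalues of the graph and its complement. For a positive proportion of graphs the two spectral radii suffice.
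\end{abstract}

\noindent\textbf{Keywords:} Generalized spectrum; Random graph; Irreducible polynomial; Invariant subspace; Totally isotropic.

\noindent\textbf{Mathematics Subject Classification:} 05C50, 05C80, 11R09, 60B20

\section{Introduction}
For a simple graph $G$ on $\{1,\ldots,n\}$, let $A$ be its adjacency matrix, $\chi(G;x)=\chi(A;x)=\det(xI-A)$ its \emph{characteristic polynomial} and $\bar G$ its complement. The eigenvalues of $G$ and those of $\bar G$ form the \emph{generalized spectrum} of $G$. We say that $G$ is \emph{DGS} if it is, up to isomorphism, the only graph with this generalized spectrum. We write $e$ for the all-one vector, and call $G$ \emph{controllable} if $e,Ae,\ldots,A^{n-1}e$ are linearly independent. A property holds for \emph{almost all} graphs if the random graph $G(n,1/2)$ has it with probability $1-o(1)$. For instance, almost all graphs are controllable \cite{OT}, and therefore have $n$ distinct eigenvalues.

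Starting with Wang and Xu \cite{WX} and Wang \cite{W17}, many arithmetic criteria for a controllable graph to be DGS have been found. Guo, Wang and Wang \cite{GWW} obtained one from the primary decomposition of $\F_p^n$ under $A$ and the position of totally isotropic invariant subspaces in it. The question behind these criteria, whether a typical graph is DGS, was recently answered by Xiang.

\begin{theorem}[\cite{Xiang}]\label{xiang}
Almost all graphs are DGS.
\end{theorem}

How many of the $2n$ eigenvalues are really needed? An eigenvalue determines all its algebraic conjugates, so this leads to the factorization of $\chi(G;x)$ over $\Q$. It is conjectured that $\chi(G;x)$ is irreducible for almost all graphs; conjectures of this kind for random matrices go back to Babai and to Vu and Wood, see \cite{FJSS,Vu}. Irreducibility is much stronger than controllability: it says that $b,Ab,\ldots,A^{n-1}b$ are independent for \emph{every} nonzero $b\in\Q^n$.

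Eberhard \cite{Eb} proved irreducibility for nonsymmetric matrices with independent entries, assuming either the extended Riemann hypothesis or that the entries are uniform modulo a product of four primes. Ferber, Jain, Sah and Sawhney \cite{FJSS} treated symmetric $\pm1$ matrices with random diagonal, under the extended Riemann hypothesis. The unconditional results for symmetric matrices that we know of concern factors of small degree \cite{OW,Xiang}. In particular, Xiang \cite{Xiang} showed that for fixed $\eta<1/27$, the characteristic polynomial of a random symmetric $\pm1$ matrix with zero diagonal has no factor of degree at most $n^\eta$, with probability $1-o(1)$.

Our main result needs no unproved hypothesis.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that the following hold for $G=G(n,1/2)$.\\
(i) With probability $1-o(1)$, every irreducible factor of $\chi(G;x)$ over $\Q$ has degree greater than $cn$.\\
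(ii) For all large $n$, with probability at least $c$, both $\chi(G;x)$ and $\chi(\bar G;x)$ are irreducible over $\Q$.
\end{theorem}

This gives the following strengthening of Theorem \ref{xiang}. Let $L$ and $\bar L$ be sets of eigenvalues of $G$ and $\bar G$, respectively. We say that $(L,\bar L)$ \emph{determines} $G$ if every graph $H$ of the same order, such that the spectrum of $H$ contains $L$ and the spectrum of $\bar H$ contains $\bar L$, is isomorphic to $G$.

\begin{corollary}\label{cor}
(i) Almost every graph is determined by a pair $(L,\bar L)$ with $|L|,|\bar L|\le 1/c$.\\
(ii) For all large $n$, a proportion at least $c/2$ of the graphs $G$ of order $n$ are determined by any one eigenvalue of $G$ together with any one eigenvalue of $\bar G$. In particular, they are determined by the spectral radii of $G$ and $\bar G$.
\end{corollary}

We prove Theorem \ref{main} (i) for a wider class of matrices.

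\begin{definition}
Let $\beta>0$. A random symmetric integral matrix $A=(a_{ij})$ is \emph{$\beta$-balanced} if the entries $a_{ij}$ with $i\le j$ are independent, and $\Pr(a_{ij}\equiv r\bmod p)\le1-\beta$ for all $i<j$, all odd primes $p$ and all integers $r$.
\end{definition}

\begin{theorem}\label{nofactor}
For every $\beta>0$ there is $c(\beta)>0$ such that, if $A$ is $\beta$-balanced of order $n$, then with probability $1-o(1)$ the polynomial $\chi(A;x)$ has no factor over $\Q$ of degree between $1$ and $c(\beta)n$.
\end{theorem}

Theorem \ref{nofactor} applies to random graphs of any fixed edge density in $(0,1)$, and to symmetric $\pm1$ matrices with zero or random diagonal. Thus it replaces the bound $n^\eta$ of \cite{Xiang} by a linear one.

\begin{remark}
We do not prove the full irreducibility conjecture, and our constant $c$ is very small. Haemers' conjecture that the spectrum of $G$ alone determines almost all graphs (see \cite{vDH}) is not settled here either.
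\end{remark}

The plan of the proof comes from the study of polynomials with random $0/1$ coefficients by Konyagin \cite{Kon} and by Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK}: exclude small factors, and then find one very large factor modulo $2$. Comparing several primes in order to exclude a degree is due to Bary-Soroker and Kozma \cite{BK}, and was applied to matrices in \cite{Eb}.

For graphs, two new ingredients are needed. The first is an asymptotic count of invariant subspaces, jointly at several primes, whose dimension may be \emph{linear} in $n$ (Proposition \ref{moments}). It extends Wood's character method \cite{Wood}; see \cite{LVW,Xiang} for related work on modules over polynomial rings. The second deals with the fact that $\chi(G;x)$ is, modulo $2$, always a square or $x$ times a square, so that the very large factor does not exist. We show that a totally isotropic subspace of $\F_2^n$ carries a uniformly random polynomial of degree about $n/2$. A computation modulo $4$ then shows that the two copies of a large irreducible factor of this polynomial almost always belong to the same irreducible factor over $\Q$ (Propositions \ref{criterion} and \ref{double}).

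\section{Preliminaries}
In this section $p$ is an odd prime. We write $\Sym_n(\F_p)$ for the space of symmetric matrices of order $n$ over $\F_p$, and $\col(V)$ for the column space of a matrix $V$. Throughout the paper, orthogonality refers to the form $u^\T v$, factors of polynomials are monic, and $n$ is large in all asymptotic estimates.

\subsection{Invariant subspaces over $\F_p$}
Let $A$ be a symmetric integral matrix. We view $\F_p^n$ as an $\F_p[x]$-module on which $x$ acts as $A$.

\begin{definition}
Let $M$ be an $\F_p[x]$-module of dimension $k$ over $\F_p$, on which $x$ acts by the matrix $T$. Let $X(M)$ be the number of $A$-invariant subspaces of $\F_p^n$ isomorphic to $M$, and put
\[
b(M)=\#\{B\in\Sym_k(\F_p)\colon BT\text{ is symmetric}\},\qquad \nu(M)=\frac{b(M)}{p^k\,|\Aut M|}.
\]
\end{definition}

For an irreducible $\phi\in\F_p[x]$ we put
\[
q_\phi=p^{\deg\phi},\qquad a_\phi=\frac1{q_\phi-1},\qquad \F_\phi=\F_p[x]/(\phi),\qquad N_\phi=X(\F_\phi).
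\]
Thus $N_\phi$ is the number of lines in the $\F_\phi$-space $\ker\phi(A)$. It is $0$, $1$ or at least $q_\phi+1$, and it is positive exactly when $\phi$ divides $\chi(A;x)$ modulo $p$. There are $(p^d+O(p^{d/2}))/d$ irreducible polynomials of degree $d$ over $\F_p$ (also when $p=2$). Hence, with an absolute implied constant,
\begin{equation}\label{pnt}
\sum_{\deg\phi=d}a_\phi=\frac1d+O(p^{-d/2}).
\end{equation}

\begin{lemma}\label{values}
Let $\phi$ be irreducible and $q=q_\phi$.\\
(i) If $M$ and $M'$ have coprime characteristic polynomials, then $X(M\oplus M')=X(M)X(M')$ and $\nu(M\oplus M')=\nu(M)\nu(M')$.\\
(ii) For $j\ge1$, both $\nu(\F_p[x]/(\phi^j))$ and $\nu(\F_\phi^j)$ are at most $2q^{-j}$.\\
(iii) We have $N_\phi(N_\phi-1)=q(q+1)X(\F_\phi^2)$. Moreover, $\nu(\F_\phi)=a_\phi$ and $q(q+1)\nu(\F_\phi^2)=a_\phi+a_\phi^2$.
\end{lemma}
\begin{proof}
The number $b(M)$ counts the symmetric bilinear forms on $M$ for which $x$ is self-adjoint. By the primary decomposition theorem, the projections onto the primary components are polynomials in $x$. So invariant subspaces and automorphisms split along these components, and distinct components are orthogonal for each such form, as in \cite{GWW}. This gives (i).

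On the ring $M=\F_p[x]/(\phi^j)$ the forms are $(u,v)\mapsto f(uv)$ with $f$ a linear functional. Hence $b(M)=|M|$ and $\nu(M)=1/(q^{j-1}(q-1))$. On $\F_\phi^j$ they are the traces of the symmetric $\F_\phi$-bilinear forms, so $\nu(\F_\phi^j)=q^{j(j-1)/2}/|\mathrm{GL}_j(\F_q)|$. Since $|\mathrm{GL}_j(\F_q)|\ge q^{j^2}/2$ for $q\ge3$, we get (ii), and the values in (iii) follow by taking $j=1,2$. Finally, two distinct lines span a unique plane, and a plane contains $q+1$ lines.
\end{proof}

\subsection{Vectors with prescribed inner products}
\begin{lemma}\label{gram}
Let $0\le a\le k\le n/4$ and $B\in\Sym_k(\F_p)$. Let $v_1,\ldots,v_a\in\F_p^n$ be linearly independent with $v_i^\T v_j=B_{ij}$. The number of ways to extend them to linearly independent vectors $v_1,\ldots,v_k$ with Gram matrix $B$ is
\[
\bigl(1+O_p(p^{-n/5})\bigr)\prod_{j=a+1}^kp^{n-j}.
\]
\end{lemma}
\begin{proof}
Given $v_1,\ldots,v_{j-1}$, the vector $v_j$ must lie in an affine space of dimension $n-j+1$ and satisfy $v_j^\T v_j=B_{jj}$. On this space the quadratic part of the equation has rank at least $n-2(j-1)\ge n/2$. A quadratic Gauss sum in one variable has absolute value $\sqrt p$, so the equation has $p^{n-j}(1+O(p^{1-n/4}))$ solutions. At most $p^{j-1}$ of them lie in the span of the earlier vectors. Now multiply over $j$.
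\end{proof}

\subsection{Symmetric matrices of small rank}
For $\Theta\in\Sym_n(\F_p)$, let $w(\Theta)$ be the number of nonzero entries above the diagonal. The saving in the next estimate is exponential in the product of the order and the rank. This is what allows us to reach linear dimension.

\begin{lemma}\label{lowrank}
For every $\rho\in(0,1)$ there is $\eta=\eta(p,\rho)\in(0,1/2)$ such that, for large $n$ and $1\le s\le\eta n$,
\[
\sum_{\Theta\in\Sym_n(\F_p),\ \rank\Theta=s}\rho^{w(\Theta)}\le p^{(1/2-\eta)sn}.
\]
\end{lemma}
\begin{proof}
If the rows indexed by $I$ form a basis of the row space of a symmetric matrix $\Theta$, then the principal submatrix $\Theta_{II}$ is invertible and
\begin{equation}\label{rows}
\Theta=\Theta_I^\T\,\Theta_{II}^{-1}\,\Theta_I,
\end{equation}
where $\Theta_I$ is the $s\times n$ matrix formed by these rows.

Let $\varepsilon>0$ be small in terms of $p$. If $w(\Theta)\le\varepsilon sn$, then $\Theta_I$ has at most $2\varepsilon sn+s\le3\varepsilon sn$ nonzero entries. By \eqref{rows}, the number of these matrices $\Theta$ is at most
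\begin{equation}\label{sparse}
n^s\sum_{j\le3\varepsilon sn}\binom{sn}{j}p^j\le n^s(p/\varepsilon)^{3\varepsilon sn}\le p^{sn/4}.
\end{equation}
The other matrices contribute at most $\rho^{\varepsilon sn/2}\,\Sigma$, where $\Sigma=\sum_{\rank\Theta=s}\rho_1^{w(\Theta)}$ and $\rho_1=\sqrt\rho$.

To bound $\Sigma$, use \eqref{rows} to write $\Theta_{ij}=u_i^\T Bu_j$, with $B$ invertible of order $s$ and $u_1,\ldots,u_n\in\F_p^s$. Put $h=\lfloor n/2\rfloor$ and keep only the entries with $i\le h<j$. Summing over $B$ and $u_{h+1},\ldots,u_n$ gives
\[
\Sigma\le p^{s^2}\sum_{u=(u_1,\ldots,u_h)}Z(u)^{n-h},\qquad Z(u)=\sum_{v\in\F_p^s}\rho_1^{\#\{i\le h\,:\,u_i^\T v\ne0\}}.
\]
Fix an integer $t\ge1$ with $1+p\rho_1^t\le\rho^{-\varepsilon/8}$. Given $u$, choose disjoint sets $I_1,\ldots,I_t\subset\{1,\ldots,h\}$ in turn, so that $I_j$ indexes a basis of the span of the vectors not used before. Their sizes satisfy $d_1\ge\cdots\ge d_t=:d$. By H\"older's inequality,
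\begin{align*}
Z(u)&\le\prod_{j=1}^t\Bigl(\sum_v\rho_1^{t\,\#\{i\in I_j\,:\,u_i^\T v\ne0\}}\Bigr)^{1/t}\\
&=\prod_{j=1}^t\Bigl(p^{s-d_j}\bigl(1+(p-1)\rho_1^t\bigr)^{d_j}\Bigr)^{1/t}\le p^{s-d}\rho^{-\varepsilon s/8}.
\end{align*}
All the unused vectors lie in the span of those indexed by $I_t$. Hence at most $(2np^s)^{ts}p^{dh}$ tuples $u$ have a given value of $d$. As $dh+(s-d)(n-h)\le s(n+1)/2$, we obtain
\[
\Sigma\le(s+1)p^{s^2+s}(2np^s)^{ts}\cdot\rho^{-\varepsilon sn/8}p^{sn/2}.
\]
The factor before the dot has logarithm $O(s(s+\log n))$, so it is at most $\rho^{-\varepsilon sn/8}$ when $s\le\eta n$ and $\eta$ is small. With \eqref{sparse}, the sum in the lemma is at most $p^{sn/4}+\rho^{\varepsilon sn/4}p^{sn/2}$. Decreasing $\eta$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{nofactor}}
Throughout this section $A$ is $\beta$-balanced. A factor of $\chi(A;x)$ over $\Q$ has integer coefficients, and so gives a factor of the same degree modulo every prime. We show that this is unlikely to happen at several primes at once.

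\subsection{The number of invariant subspaces}
\begin{proposition}\label{moments}
Let $\cP$ be a finite set of odd primes. There is $\gamma=\gamma(\cP,\beta)>0$ such that, for any $\F_p[x]$-modules $M_p$ $(p\in\cP)$ of dimension at most $\gamma n$,
\[
\E\prod_{p\in\cP}X(M_p)=\bigl(1+O(2^{-\gamma n})\bigr)\prod_{p\in\cP}\nu(M_p).
\]
The implied constant depends only on $\cP$ and $\beta$.
\end{proposition}
\begin{proof}
We first consider one prime and drop the subscript $p$. Let $x$ act on $M$ by the matrix $T$ of order $k\le n/4$. Then $|\Aut M|\,X(M)$ is the number of $n\times k$ matrices $V$ of rank $k$ over $\F_p$ with $AV=VT$. Such a matrix belongs to the set $\mathcal V$ of matrices of rank $k$ for which $V^\T VT$ is symmetric. By Lemma \ref{gram},
\begin{equation}\label{sizeV}
|\mathcal V|=\bigl(1+O(p^{-n/5})\bigr)\,b(M)\,p^{nk-\binom{k+1}2}.
\end{equation}

Fix $V\in\mathcal V$ and put $U=\col(V)$. The kernel of the map $S\mapsto SV$ on $\Sym_n(\F_p)$ is spanned by the matrices $zz^\T$ with $z\in U^\perp$, and has codimension $nk-\binom k2$. By comparing dimensions, the image consists of all $Y$ with $V^\T Y$ symmetric. So the solutions of $SV=VT$ form a coset of the kernel. Under the pairing $\tr(\Theta S)$, the annihilator of the kernel is
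\[
\mathcal T_V=\{\Theta\in\Sym_n(\F_p)\colon\Theta U^\perp\subset U\},\qquad|\mathcal T_V|=p^{nk-\binom k2}.
\]

We claim that a matrix $\Theta$ of rank $s\ge1$ lies in no $\mathcal T_V$ if $s>2k$, and that otherwise
\begin{equation}\label{few}
\#\{V\in\mathcal V\colon\Theta\in\mathcal T_V\}\le4p^{-s(n-4k)/2}\,|\mathcal V|.
\end{equation}
Let $\Theta\in\mathcal T_V$ and $U_0=U\cap\col(\Theta)$. Since $U^\perp\cap\ker\Theta=(U+\col(\Theta))^\perp$, the space $\Theta U^\perp$ has dimension $s-\dim U_0$. It is contained in $U_0$, so $k\ge\dim U_0\ge a:=\lceil s/2\rceil$. Hence $VC=Y$ for some $k\times a$ matrix $C$ and some $n\times a$ matrix $Y$ with independent columns in $\col(\Theta)$. There are at most $p^{(k+s)a}$ pairs $(C,Y)$. Fix one, complete $C$ to an invertible matrix $C'$, and fix one of the $b(M)$ possible values of $V^\T V$. Then the first $a$ columns and the Gram matrix of $VC'$ are prescribed. By Lemma \ref{gram} and \eqref{sizeV}, the proportion of $V\in\mathcal V$ with $\Theta\in\mathcal T_V$ is therefore at most
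\[
4p^{(k+s)a}\,p^{-na+\binom{a+1}2}\le4p^{-a(n-4k)}.
\]
This proves the claim.

Now take $V_p\in\mathcal V_p$ for each $p\in\cP$. By orthogonality of characters,
\begin{equation}\label{fourier}
\Pr(AV_p=V_pT_p\text{ for all }p)=\prod_p|\mathcal T_{V_p}|^{-1}\sum_{(\Theta_p)\in\prod_p\mathcal T_{V_p}}\zeta_{(\Theta_p)}\,\E\exp\Bigl(2\pi\mathrm i\sum_p\frac{\tr(\Theta_pA)}p\Bigr),
\end{equation}
where the numbers $\zeta_{(\Theta_p)}$ have absolute value $1$, and the term with all $\Theta_p=0$ equals $1$.

Let $m=\prod_{p\in\cP}p$. For $i<j$, the coefficient $\theta=\sum_p2(\Theta_p)_{ij}/p$ of $a_{ij}$ is a nonzero element of $m^{-1}\Z/\Z$ as soon as one of the entries $(\Theta_p)_{ij}$ is nonzero. In that case, with $a_{ij}'$ an independent copy of $a_{ij}$,
\[
|\E\exp(2\pi\mathrm i\theta a_{ij})|^2=\E\cos\bigl(2\pi\theta(a_{ij}-a'_{ij})\bigr)\le1-\beta\bigl(1-\cos(2\pi/m)\bigr).
\]
There are at least $|\cP|^{-1}\sum_pw(\Theta_p)$ such pairs $i<j$. By independence, the expectation in \eqref{fourier} has absolute value at most $\prod_p\rho^{w(\Theta_p)}$ for some $\rho=\rho(\cP,\beta)\in(0,1)$.

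Sum \eqref{fourier} over all $(V_p)$ and divide by $\prod_p|\Aut M_p|$. By \eqref{sizeV}, the terms with all $\Theta_p=0$ give $\prod_p\nu(M_p)$ with an exponentially small relative error. Relative to them, the other terms contribute at most $\prod_p(1+\varepsilon_p)-1$, where by \eqref{few} we may take
\[
\varepsilon_p=4\sum_{s=1}^{2k_p}p^{-s(n-4k_p)/2}\sum_{\rank\Theta=s}\rho^{w(\Theta)}.
\]
Let $\eta=\min_p\eta(p,\rho)$ be given by Lemma \ref{lowrank}. If $k_p\le\eta n/4$, then $\varepsilon_p\le4\sum_{s\ge1}p^{-s\eta n/2}$. The proposition follows with $\gamma=\eta/4$.
\end{proof}

We shall use this result in the following form. A \emph{test function} at $p$ is a real linear combination $F$ of products
\[
\prod_{\phi\in\Phi}N_\phi\prod_{\phi\in\Psi}N_\phi(N_\phi-1),
\]
where $\Phi$ and $\Psi$ are disjoint finite sets of irreducible polynomials over $\F_p$. Its \emph{size} is the largest value of $\sum_\Phi\deg\phi+2\sum_\Psi\deg\phi$ that occurs. Let $\langle F\rangle$ be the number obtained by replacing each factor $N_\phi$ $(\phi\in\Phi)$ by $a_\phi$, and each factor $N_\phi(N_\phi-1)$ $(\phi\in\Psi)$ by $a_\phi+a_\phi^2$. Let $\|F\|$ be obtained in the same way after taking the absolute values of the coefficients. By Lemma \ref{values} and Proposition \ref{moments}, test functions $F_p$ of size at most $\gamma n$ satisfy
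\begin{equation}\label{test}
\E\prod_{p\in\cP}F_p=\prod_{p\in\cP}\langle F_p\rangle+O\Bigl(2^{-\gamma n}\prod_{p\in\cP}\|F_p\|\Bigr).
\end{equation}
If $N=\sum_{\phi\in\Phi}N_\phi$ and $\lambda=\sum_{\phi\in\Phi}a_\phi$, then expanding $N(N-1)$ gives
\begin{equation}\label{two}
\langle N\rangle=\lambda,\qquad\langle N(N-1)\rangle=\lambda^2+\lambda.
\end{equation}

\subsection{Factors of large degree}
In this subsection $\cP=\{3,5,7,11,13,17,19\}$ and $c=\gamma(\cP,\beta)/9$.

\begin{proposition}\label{large}
For every $\delta>0$ there is $k_0$ such that, for large $n$, the probability that $\chi(A;x)$ has a factor over $\Q$ of degree in $[k_0,cn]$ is at most $3\delta$.
\end{proposition}
\begin{proof}
We discard two events of probability at most $\delta$ each, and then apply a sieve.

\emph{Repeated factors.} If $\phi^2$ divides $\chi(A;x)$ modulo $p$, then $\F_p^n$ contains a copy of $\F_p[x]/(\phi^2)$ or of $\F_\phi^2$. For $\deg\phi\le cn$ this has probability $O(q_\phi^{-2})$, by Proposition \ref{moments} and Lemma \ref{values} (ii). The sum over all $\phi$ with $d_0<\deg\phi\le cn$ is $O(p^{-d_0})$. Now let $\deg\phi\le d_0$ and fix $j$. If $\phi$ has multiplicity greater than $j^2$, then $\F_p^n$ contains a copy of $\F_p[x]/(\phi^j)$ or of $\F_\phi^j$, which has probability $O(q_\phi^{-j})$. Choosing first $d_0$ and then $j$ large, we find $R=R(\delta)$ such that the following holds with probability at least $1-\delta$.
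\begin{itemize}
\item[(a)] For each $p\in\cP$, the repeated irreducible factors of $\chi(A;x)$ modulo $p$ that have degree at most $cn$ have total degree at most $R$, counted with multiplicity.
\end{itemize}

\emph{The number of factors.} For $p\in\cP$ and $i\ge1$, let $\Phi_i$ be the set of irreducible $\phi\in\F_p[x]$ with $2^{i-1}\le\deg\phi<2^i$. By \eqref{pnt},
\begin{equation}\label{block}
\lambda_i:=\sum_{\phi\in\Phi_i}a_\phi=\log2+O(2^{-i}).
\end{equation}
Put $\Omega_\ell=\sum_{i\le\ell}\sum_{\phi\in\Phi_i}N_\phi$, and define $\ell_1$ by $2^{\ell_1-1}\le cn<2^{\ell_1}$. For $\ell\le\ell_1$, Eqs.~\eqref{test} and \eqref{two} show that $\Omega_\ell$ has mean $\ell\log2+O(1)$ and variance $O(\ell)$. As $\log2<0.7$, Chebyshev's inequality gives $\Pr(\Omega_\ell>0.7\ell)=O(1/\ell)$. We apply this to those of the numbers $\lceil1.02^{-j}\ell_1\rceil$, $j\ge0$, that are at least $\ell_0$. The total failure probability is $O(1/\ell_0)$. Since $\Omega_\ell$ is nondecreasing in $\ell$, for a large $\ell_0=\ell_0(\delta)$ the following holds with probability at least $1-\delta$.
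\begin{itemize}
\item[(b)] For each $p\in\cP$ and $\ell_0\le\ell\le\ell_1$, we have $\Omega_\ell\le0.72\ell$.
\end{itemize}

\emph{The sieve.} We use one quadratic weight for each set $\Phi_i$, in the manner of the Brun--Hooley sieve \cite{FH}. For integers $N\ge0$, the Bonferroni inequalities give
\[
H(N):=1-\frac N4+\frac{N(N-1)}{32}\ge\Bigl(\frac34\Bigr)^N.
\]
Let $\max\{2R,2^{\ell_0}\}\le k\le cn$, and define $\ell$ by $2^{\ell-1}\le k<2^\ell$. For $p\in\cP$ put
\[
F_p=\Bigl(\frac43\Bigr)^{0.72\ell}\sum_D\Bigl(\prod_{\phi\mid D}\frac34N_\phi\Bigr)\prod_{i=1}^\ell H\Bigl(\sum_{\phi\in\Phi_i,\ \phi\nmid D}N_\phi\Bigr),
\]
where $D$ runs over the monic squarefree polynomials over $\F_p$ with $k-R\le\deg D\le k$. This is a nonnegative test function of size at most $k+4\cdot2^\ell\le9k\le\gamma n$.

Suppose that (a) and (b) hold and that $\chi(A;x)$ has a factor $g$ of degree $k$ over $\Q$. Modulo $p$, let $D$ be the product of the irreducible factors of $g$ that are simple factors of $\chi(A;x)$. By (a), this $D$ occurs in the sum, and its term is at least $(3/4)^{\Omega_\ell}$. By (b), we get $F_p\ge1$. Consequently,
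\begin{equation}\label{markov}
\Pr\bigl(\text{(a), (b), and $\chi(A;x)$ has a factor of degree $k$}\bigr)\le\E\prod_{p\in\cP}F_p.
\end{equation}

We now estimate $\langle F_p\rangle$. Put $\kappa(t)=1-t/4+(t^2+t)/32$, which is positive for all real $t$, and let $\lambda_i^D$ be the sum of $a_\phi$ over the $\phi\in\Phi_i$ not dividing $D$. By \eqref{two},
\[
\langle F_p\rangle=\Bigl(\frac43\Bigr)^{0.72\ell}\sum_D\Bigl(\prod_{\phi\mid D}\frac34a_\phi\Bigr)\prod_{i=1}^\ell\kappa(\lambda_i^D).
\]
Separating the factors of degree at most $\ell$ from the others, we have
\[
\sum_{\phi\mid D}a_\phi\le\sum_{\deg\phi\le\ell}a_\phi+2k\,3^{-\ell}=O(\log\ell).
\]
With \eqref{block}, this gives $\sum_{i\le\ell}|\lambda_i^D-\log2|=O(\log\ell)$, and hence
\[
\prod_{i=1}^\ell\kappa(\lambda_i^D)\le\ell^{O(1)}\kappa(\log2)^\ell.
\]
Next, let $S(j)$ be the sum of $\prod_{\phi\mid D}\frac34a_\phi$ over the monic squarefree $D$ of degree $j$. Writing $j=\sum_{\phi\mid D}\deg\phi$ and using \eqref{pnt}, we obtain for $j\ge1$
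\[
jS(j)\le\sum_{d=1}^j\Bigl(d\sum_{\deg\phi=d}a_\phi\Bigr)S(j-d)=O\Bigl(\prod_{\deg\phi\le j}\bigl(1+\tfrac34a_\phi\bigr)\Bigr)=O(j^{3/4}).
\]
So $S(j)=O(2^{-\ell/4})$ for $k-R\le j\le k$. Since
\[
(4/3)^{0.72}\cdot2^{-1/4}\cdot\kappa(\log2)=0.893\ldots<0.9<2^{-0.15},
\]
we conclude that $0\le\langle F_p\rangle=O_R(k^{-0.15})$. The same computation with absolute values gives $\|F_p\|=O_R(k^{O(1)})$.

There are seven primes in $\cP$, so by \eqref{test} the right side of \eqref{markov} is
\[
O_R\bigl(k^{-1.05}+n^{O(1)}2^{-\gamma n}\bigr).
\]
The sum over $k_0\le k\le cn$ is at most $\delta$ when $k_0$ and $n$ are large.
\end{proof}

\subsection{Factors of bounded degree}
\begin{proposition}\label{bounded}
For fixed $k_0$, the probability that $\chi(A;x)$ has a factor over $\Q$ of degree between $1$ and $k_0$ tends to $0$.
\end{proposition}
\begin{proof}
For an odd prime $p$, list the irreducible polynomials over $\F_p$ of degree at most $k_0$ as $\phi_1,\phi_2,\ldots$, and define
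\[
U_\phi=1-N_\phi+\frac{N_\phi(N_\phi-1)}{q_\phi+1}=\frac{(N_\phi-1)(N_\phi-q_\phi-1)}{q_\phi+1},\qquad F_p=\sum_iN_{\phi_i}\prod_{j<i}U_{\phi_j}.
\]
We always have $U_\phi\ge0$, and $U_\phi=1$ when $N_\phi=0$. So $F_p\ge0$. If $\chi(A;x)$ has a factor as in the statement, then $F_p\ge1$, as one sees from the first $i$ with $N_{\phi_i}>0$.

Now $\langle U_\phi\rangle=(1-a_\phi)(1+O(q_\phi^{-2}))$ and $\sum_\phi q_\phi^{-2}=O(1/p)$. Therefore
\[
0\le\langle F_p\rangle\le\bigl(1+O(1/p)\bigr)\sum_ia_{\phi_i}\prod_{j<i}(1-a_{\phi_j})=\bigl(1+O(1/p)\bigr)\Bigl(1-\prod_i(1-a_{\phi_i})\Bigr).
\]
By \eqref{pnt}, the last product is at least $2c_1/k_0$ for an absolute constant $c_1>0$. Thus $\langle F_p\rangle\le1-c_1/k_0$ for all sufficiently large $p$. Apply \eqref{test} to a fixed set of $t$ such primes. The test functions do not depend on $n$, so the probability in question is at most $(1-c_1/k_0)^t+o(1)$. As $t$ is arbitrary, it tends to $0$.
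\end{proof}

\begin{proof}[Proof of Theorem \ref{nofactor}]
Combine Propositions \ref{large} and \ref{bounded}, and note that $c$ does not depend on $\delta$.
\end{proof}

\section{Proof of Theorem \ref{main}}
In this section $A$ is the adjacency matrix of a graph $G$ of order $n\ge4$. Vectors are taken over $\F_2$ unless stated otherwise.

\subsection{A criterion for a large irreducible factor}
\begin{definition}
Let $y_0=e$ if $n$ is even, and $y_0=Ae$ if $n$ is odd. Put $y_j=A^jy_0$, and let $\K\subset\F_2^n$ be the span of $y_0,y_1,\ldots$. We denote by $\mu(G;x)\in\F_2[x]$ the characteristic polynomial of $A|_\K$.
\end{definition}

Over any field of characteristic $2$ we have
\begin{equation}\label{char2}
v^\T Av=0,\qquad v^\T v=(e^\T v)^2.
\end{equation}
It follows by induction that $e^\T A^je$ is even for all $j\ge1$, a fact also used in \cite{W17}. Hence $\K$ is totally isotropic and orthogonal to $e$, and $\deg\mu(G;x)=\dim\K\le n/2$.

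Identify $y\in\K$ with its support, a set of vertices of even size. Define
\[
\sigma(y)=\tfrac12|y|\bmod2,\qquad\tau(y)=\sum_{i<j}a_{ij}y(i)y(j)\bmod2,
\]
where $y(i)$ is the $i$-th coordinate of $y$. So $\tau(y)$ is the parity of the number of edges inside $y$. Since $y^\T y'=y^\T Ay'=0$ for $y,y'\in\K$, both $\sigma$ and $\tau$ are linear on $\K$.

\begin{proposition}\label{criterion}
Let $\phi$ be an irreducible factor of $\mu(G;x)$ of degree $d>n/3$, and let $V=\K\cap\ker\phi(A)$. Suppose that
\begin{equation}\label{key}
\tau(y)\ne\sigma\bigl(A^{2^{d-1}}y\bigr)\quad\text{for some }y\in V.
\end{equation}
Then $\chi(G;x)$ has an irreducible factor over $\Q$ of degree at least $2d$.
\end{proposition}
\begin{proof}
The module $\K$ is cyclic, so $V\cong\F_2[x]/(\phi)$. Let $\F=\F_{2^d}$, and let $\lambda\in\F$ be a root of $\phi$. As $d\ge2$, we have $\lambda\ne0$. Choose an eigenvector $v\in V\otimes\F$ for $\lambda$. Its Galois conjugates span $V\otimes\F$.

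We first show that $E=\ker(A-\lambda I)\subset\F^n$ is spanned by $v$. Since $3d>n$, the algebraic multiplicity of $\lambda$ is at most $2$. So if $\dim E\ge2$, then $E$ is the whole primary component of $\lambda$. For $u\in E$, Eq.~\eqref{char2} gives $\lambda(e^\T u)^2=u^\T Au=0$. Hence $E$ is orthogonal to every $A^je$, and in particular to $v$. The other primary components of the symmetric matrix $A$ are orthogonal to $E$, and so to $v$ as well. Then $v$ is orthogonal to $\F^n$, which is impossible.

Let $g\in\Z[x]$ be an irreducible factor of $\chi(G;x)$ whose reduction modulo $2$ is divisible by $\phi$. Suppose that $\deg g<2d$. Then $\lambda$ is a simple root of this reduction. Let $\mathcal O$ be the ring of integers of the unramified extension of $\Q_2$ with residue field $\F$. By Hensel's lemma, $g$ has a root $\alpha\in\mathcal O$ that reduces to $\lambda$. Take $u\in\mathcal O^n\setminus2\mathcal O^n$ with $Au=\alpha u$. After multiplying $u$ by a unit, we may assume that it reduces to $v$.

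Let $z_1,\ldots,z_d$ be a basis of $V$, regarded as integral $(0,1)$-vectors, and write $u=\sum_ic_iz_i+2z$ with $c_i\in\mathcal O$ and $z\in\mathcal O^n$. All the integers $z_i^\T z_j$ and $z_i^\T Az_j$ are even. Therefore
\[
u^\T u\equiv2\sum_ic_i^2\sigma(z_i),\qquad u^\T Au\equiv2\sum_ic_i^2\tau(z_i)\pmod{4\mathcal O}.
\]
Extend $\sigma$ and $\tau$ to $\F$-linear functionals on $V\otimes\F$. Dividing the equation $u^\T Au=\alpha u^\T u$ by $2$ and reducing modulo $2$ gives $\tau(v)^2=\lambda\sigma(v)^2$. The square root of $\lambda$ is $\lambda^{2^{d-1}}$, so
\[
\tau(v)=\sigma\bigl(A^{2^{d-1}}v\bigr).
\]
This is a linear equation defined over $\F_2$. It therefore holds for all the conjugates of $v$, and so on all of $V$. This contradicts \eqref{key}.
\end{proof}

\subsection{The subspace $\K$ of a random graph}
From now on $G=G(n,1/2)$, so that $A$ is a uniformly random alternating matrix over $\F_2$. Put $h=\lfloor n/2\rfloor$ and $r=\dim\K$.

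\begin{lemma}\label{krylov}
(i) For $t\ge0$ we have $\Pr(r\le h-t)=O(4^{-t})$.\\
(ii) Given $r$, the polynomial $\mu(G;x)$ is uniformly distributed over the monic polynomials of degree $r$ in $\F_2[x]$.\\
(iii) With probability $1-o(1)$, every nonzero vector of $\K$ has at least four nonzero coordinates.
\end{lemma}
\begin{proof}
Suppose that the values of $A$ on a subspace $U$ have been revealed, and let $y\notin U$. Writing the alternating form in a basis that contains $y$ and a basis of $U$, we see that $Ay$ is uniformly distributed over the vectors $z$ with
\[
y^\T z=0\quad\text{and}\quad u^\T z=(Au)^\T y\ \text{ for all }u\in U.
\]
We reveal $y_0,y_1,\ldots$ in turn. Let $\K_j$ be the span of $y_0,\ldots,y_{j-1}$, and stop at the first $j$ with $y_j\in\K_j$, that is, at $j=r$. Before step $j\ge1$, the values of $A$ are known on $y_0,\ldots,y_{j-2}$, and also on $e$ if $n$ is odd. The right sides $(Au)^\T y_{j-1}$ of the equations above all vanish, because $\K$ is totally isotropic. Thus $y_j$ is uniformly distributed in $(\K_j+\langle e\rangle)^\perp$. This space contains $\K_j$ and has dimension $2h-j$. For odd $n$ the same is true at step $j=0$.

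Given that step $j$ is reached, the process stops there with probability $2^{2j-2h}$, which proves (i). If it stops, then $y_j$ is uniformly distributed in $\K_j$. Its coordinates in the basis $y_0,\ldots,y_{j-1}$ are the lower coefficients of $\mu(G;x)$, which proves (ii).

All vectors of $\K$ have even weight, so for (iii) we fix a vector $u$ of weight $2$. Note that $u\ne e$, and that $u\in\K_j+\langle e\rangle$ only if $u\in\K_j$. The probability that $u$ first enters the span at a step $j<n/4$ is at most $\sum_{j<n/4}2^{2j-2h}=O(2^{-n/2})$. At a step with $u\notin\K_j$, we have $u^\T y_j=1$ with conditional probability $1/2$, and this forces $u\notin\K$. Hence $\Pr(u\in\K)=O(2^{-n/4})$. A union bound over the $\binom n2$ choices of $u$ gives (iii).
\end{proof}

\begin{proposition}\label{double}
With probability $1-o(1)$ the following holds: if $\mu(G;x)$ has an irreducible factor of degree $d>n/3$, then $\chi(G;x)$ has an irreducible factor over $\Q$ of degree at least $2d$.
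\end{proposition}
\begin{proof}
Condition on $r$ and $y_0,\ldots,y_r$. We may assume that the conclusion of Lemma \ref{krylov} (iii) holds and that $\mu(G;x)$ has an irreducible factor $\phi$ of degree $d>n/3$. This factor is unique, since $r\le n/2$. The conditioning determines $V=\K\cap\ker\phi(A)$ and the right side of \eqref{key}. It leaves $A$ uniformly distributed in a coset of the space $\mathcal A$ of alternating matrices that annihilate $\K'=\K+\langle e\rangle$.

For $a,b\in\K'^\perp$, the matrix $ab^\T+ba^\T$ belongs to $\mathcal A$. Adding it to $A$ changes $\tau(y)$, for $y\in\K$, by
\[
\sum_{i\ne j}a(i)b(j)y(i)y(j)=(a^\T y)(b^\T y)+\sum_ia(i)b(i)y(i)=\sum_ia(i)b(i)y(i).
\]
Let $Y$ be the subspace of those $y\in\K$ for which the last sum vanishes for all $a,b\in\K'^\perp$. The restriction $\tau|_V$ is an affine function of $A$ on the coset, and its rank is at least $d-\dim Y$. So \eqref{key} fails with conditional probability at most $2^{\dim Y-d}$.

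We claim that $\dim Y\le n/4$. Write $\circ$ for the coordinatewise product. If $y\in Y$ and $a\in\K'^\perp$, then $y\circ a\in\K'$ by the definition of $Y$. The weight of $y\circ a$ is even because $y^\T a=0$, so in fact $y\circ a\in\K$. Now let $y,y'\in Y$. Since $\K\subset\K'^\perp$, we get $y\circ y'\in\K$. Moreover, for $a,b\in\K'^\perp$,
\[
\sum_ia(i)b(i)(y\circ y')(i)=\sum_i(y'\circ a)(i)\,b(i)\,y(i)=0,
\]
because $y'\circ a\in\K'^\perp$. Thus $Y$ is closed under $\circ$. Its nonzero vectors of minimal support then have pairwise disjoint supports and form a basis. Each of them has weight at least $4$, and the claim follows.

Hence \eqref{key} fails with conditional probability at most $2^{-n/12}$, and Proposition \ref{criterion} completes the proof.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem \ref{main}]
The adjacency matrix of $G(n,1/2)$ is $\frac12$-balanced. Let $c$ be the smaller of $1/4$ and the constant given by Theorem \ref{nofactor} for $\beta=1/2$. Then (i) holds.

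Put $d_0=\lceil(1-c)n/2\rceil$, so that $d_0>n/3$. Let $\mathcal E$ be the event that $\mu(G;x)$ has an irreducible factor of degree at least $d_0$. By Lemma \ref{krylov} (i), we have $h-\log n\le r\le h$ with probability $1-o(1)$. For such $r$, a polynomial of degree $r$ has at most one irreducible factor of degree at least $d_0$. By Lemma \ref{krylov} (ii), a given polynomial of degree $d\le r$ divides $\mu(G;x)$ with conditional probability $2^{-d}$. Therefore
\[
\Pr(\mathcal E\mid r)=\sum_{d=d_0}^r\Bigl(\frac1d+O(2^{-d/2})\Bigr)=\log\frac1{1-c}+o(1).
\]

The same event serves for the complement. Modulo $2$, the adjacency matrix of $\bar G$ is $ee^\T+I+A$. It maps $e$ to $Ae$ when $n$ is odd, and it acts on $\K$ as $A+I$. So $G$ and $\bar G$ have the same vector $y_0$ and the same space $\K$, and $\mu(\bar G;x)=\mu(G;x+1)$.

The graph $\bar G$ is also distributed as $G(n,1/2)$. Outside an event of probability $o(1)$, the conclusions of (i) and of Proposition \ref{double} thus hold for both $G$ and $\bar G$. If in addition $\mathcal E$ occurs, then each of $\chi(G;x)$ and $\chi(\bar G;x)$ has an irreducible factor of degree at least $(1-c)n$. The cofactor has degree at most $cn$, and so equals $1$ by (i). Since $\log\frac1{1-c}>c$, this proves (ii).
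\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For almost all graphs $G$, the graph is DGS by Theorem \ref{xiang}, and $\chi(G;x)$ and $\chi(\bar G;x)$ are squarefree by \cite{OT}. By Theorem \ref{main} (i), each of the two polynomials has at most $1/c$ irreducible factors. Form $L$ and $\bar L$ by taking one root from each factor.

Let $H$ be a graph of order $n$ such that the spectra of $H$ and $\bar H$ contain $L$ and $\bar L$, respectively. Then $\chi(H;x)$ is divisible by every irreducible factor of $\chi(G;x)$, so the two polynomials are equal. Likewise $\chi(\bar H;x)=\chi(\bar G;x)$. Hence $H$ is isomorphic to $G$, which proves (i). By Theorem \ref{main} (ii), with probability at least $c-o(1)$ the graph $G$ is DGS and both polynomials are irreducible. Any one root of each may then be used, which proves (ii).
\end{proof}

\section{Examples}
Proposition \ref{criterion} can be checked by linear algebra over $\F_2$. In the first example it proves the irreducibility of a polynomial that is a square modulo $2$.

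\medskip
\noindent\textbf{Example 1} Let $n=6$, and let $G$ have the edges $13$, $14$, $15$, $25$, $35$ and $46$. Let $u_1,u_2,u_3$ be the indicator vectors of $\{1,2\}$, $\{3,4\}$ and $\{5,6\}$. Over $\F_2$,
\[
Au_1=u_2,\qquad Au_2=u_3,\qquad Au_3=u_1+u_2.
\]
The span of these vectors contains $e$, and $x^3+x+1$ is irreducible. So $V=\K=\langle u_1,u_2,u_3\rangle$ and $\mu(G;x)=x^3+x+1$. None of the three pairs is an edge, so $\tau$ vanishes on $V$. On the other hand, $\sigma(u_1)=1$ and $A$ is invertible on $V$. Thus \eqref{key} holds, and
\[
\chi(G;x)=x^6-6x^4-2x^3+7x^2+2x-1
\]
is irreducible over $\Q$.

\medskip
The second example shows that condition \eqref{key} cannot be omitted.

\medskip
\noindent\textbf{Example 2} Let $G$ be the path with edges $12$, $23$ and $34$. Over $\F_2$ we have $Ae=(1,0,0,1)^\T$, $A^2e=(0,1,1,0)^\T$ and $A^3e=e$. Hence $\mu(G;x)=x^2+x+1$, which is irreducible of degree $d=2>n/3$. Here
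\[
\tau(e)=1=\sigma(A^2e),\qquad\tau(Ae)=0=\sigma(A^3e),
\]
so \eqref{key} fails. Indeed, $\chi(G;x)=(x^2-x-1)(x^2+x-1)$.

\end{document}
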